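\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\Int}{\operatorname{int}}

\title[Volume and epimorphisms]{A linear volume bound for epimorphisms of knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the group of a knot $K$ maps onto the group of a knot $K'$,
then the simplicial volume of $K'$ is at most a universal constant times that
of $K$. Nothing is assumed about the degree or the peripheral structure. This
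answers Simon's volume question up to a multiplicative constant.
\end{abstract}

\maketitle

\section{Introduction}

A proper map of nonzero degree between $3$-manifolds cannot increase simplicial
volume, by a classical observation of Gromov (\cite[Chapter 6]{Th}). A question
usually attributed to Jonathan Simon asks whether an epimorphism between knot
groups has the same property, (cf.~\cite{SW}, and \cite[Problem 1.12]{Ki} for
its companions). Such an epimorphism may kill the longitude, or may not respect
the peripheral subgroups at all. The fundamental class then gives no
information.

Write $\Vol(M)$ for the total volume of the hyperbolic JSJ pieces of a
$3$-manifold $M$, and $\Vol(K)$ for that of the exterior of a knot $K\subset
S^3$. This is the simplicial volume times a fixed constant (\cite{So}). Our
main result is the following:

\begin{theorem}\label{main}
There is a universal constant $C$ such that if the group of a knot $K$ maps
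onto the group of a knot $K'$, then
$$\Vol(K')\leq C\cdot\Vol(K).$$
\end{theorem}

Simon's question asks for $C=1$, and we do not prove that. To our knowledge,
however, $\Vol(K')$ was not known to be bounded by any function of $\Vol(K)$.
The closest earlier result is due to Ian Agol and Yi Liu (\cite{AL}), who
bounded $\Vol(K')$ by the presentation length of the group of $K$ in their
proof of Simon's finiteness conjecture. Presentation length is unbounded on
knots of bounded volume, for example on twist knots, and also on knots of volume
zero. Theorem \ref{main} shows that a knot of volume zero dominates only knots
of volume zero. It also shows that the hyperbolic knots dominated by knots of
volume at most $V$ all come from finitely many manifolds by Dehn filling.

Simon's parallel question for the genus was answered recently by Pablo
S\'anchez-Peralta (\cite{SP}), as a case of an inequality between Thurston norms
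conjectured by Friedl and L\"uck. Our bound holds in a similar setting. We call a
compact, connected, orientable, irreducible $3$-manifold \emph{admissible} if
its fundamental group is infinite and its boundary is a possibly empty union of
incompressible tori.

\begin{theorem}\label{main-general}
Let $N$ and $M$ be admissible, with $b_1(M)>0$. If a map $N\to M$ is
$\pi_1$-surjective and induces an isomorphism on rational homology, then
$\Vol(M)\leq C\cdot\Vol(N)$.
\end{theorem}

Some homological assumption is needed, since every finitely generated group is a
quotient of the group of a product of a surface and a circle. For knots we also
obtain two refinements:

\begin{theorem}\label{main-refined}
Suppose the group of $K$ maps onto the group of $K'$.
\begin{enumerate}[(1)]
\item If $K$ has a reduced diagram with $t\geq1$ twist regions, then
$\Vol(K')\leq\pi(6t-4)$. If $K$ is hyperbolic and alternating, then
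$\Vol(K')\leq 10.3\,\Vol(K)+25.2$.
\item If $K'$ is hyperbolic, then $\Vol(K')\leq C\cdot\Vol(N_0)$ for a single JSJ
piece $N_0$ of the exterior of $K$. Hence $\Vol(K')\leq\Vol(K)$ if no piece
has volume greater than $\Vol(K)/C$.
\end{enumerate}
\end{theorem}

Our viewpoint resembles that of Liu's J{\o}rgensen-Thurston theorem for
homomorphisms (\cite{Li}). There the source group is fixed, and the targets are
Dehn fillings of finitely many manifolds. Everything that varies is confined to
abelian subgroups, which are enlarged by Dehn extensions and then filled. We
work on the side of the \emph{source}, measuring it by a length which
ignores whatever happens inside such subgroups. That length is linear in the
volume once the Seifert fibered pieces are shown to cost nothing, (Section
\ref{Sec-manifold}). It still bounds the volume of the target, (Proposition
\ref{relBound}).

The area method behind Proposition \ref{relBound} is due to Cooper (\cite{Co}),
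and the use of the first Betti number to apply it to epimorphisms is due to Agol
and Liu. Lengths relative to elementary subgroups were compared with volume by
Delzant and Potyagailo (\cite{DP}), for the fundamental group of a hyperbolic
manifold itself. Theorem \ref{main} and Theorem \ref{main-refined}(1) do not
use \cite{SP}.

\section{Preliminaries}

This section fixes terminology and states the results that we quote.

\subsection{The J{\o}rgensen-Thurston Theorem}
We use the following quantitative form, (\cite[Section 5.11]{Th}, with a
detailed proof in \cite{KR}).

\begin{theorem}\label{JT}
There is a constant $C_0$ with the following property. Every orientable
hyperbolic $3$-manifold $J$ of finite volume contains a possibly empty link of
closed geodesics whose exterior, with the cusps truncated, has a triangulation
with at most $C_0\vol(J)$ tetrahedra.
\end{theorem}

The constant in our theorems is $C=2\pi C_0$.

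\subsection{Nonpositively curved metrics}\label{Subsec-metric}
Let $M$ be admissible with at least one hyperbolic piece, and let
$\Gamma=\pi_1(M)$. By Leeb (\cite{Le}), $M$ has a smooth nonpositively curved
metric with totally geodesic boundary. His construction changes the hyperbolic
metrics only in the cusps, and the change may begin arbitrarily deep. So for any
$\epsilon>0$ we may assume that $M$ contains a compact submanifold $O$ which is
isometric to the disjoint union of the hyperbolic pieces, truncated along
horospherical tori, with
\begin{equation}\label{eqCore}
\vol(O)\geq\Vol(M)-\epsilon,\qquad \area(\partial O)\leq\epsilon.
\end{equation}
We may also assume that $O\subset\Int M$ and that the curvature is $-1$ near $O$.

The universal cover $\tilde M$ is a CAT(0) space, and $\Gamma$ is torsion-free.
For $z\neq1$ in $\Gamma$, let $\Min(z)\subset\tilde M$ be the union of the axes
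of $z$. It is nonempty, closed, convex, and invariant under the normalizer of
$\langle z\rangle$, and any two axes bound a flat strip (\cite[II.6]{BH}). No
flat strip meets the preimage of $O$. Therefore the image of $\Min(z)$ in $M$
either misses $O$ or is a single closed geodesic.

\subsection{Relative presentations}
We call a subgroup of $\Gamma$ \emph{elementary} if it is trivial or has an
infinite cyclic normal subgroup. In particular abelian subgroups are elementary.

\begin{definition}\label{relPres}
Let $\phi:G\to\Gamma$ be a homomorphism. A \emph{relative presentation} for
$\phi$ is a pair $(P,E)$ as follows. The space $P$ is a finite connected CW
complex with $\pi_1(P)=G$, whose $2$-cells are attached along edge paths. The
subcomplex $E$ contains all the vertices, and the group of each component of $E$
has elementary image under $\phi$. An edge is \emph{free} if it is not in $E$.
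The \emph{length} of the pair is
$$\ell(P,E)=\sum_{\sigma}\max\{n(\sigma)-2,\,0\},$$
where $\sigma$ runs over the $2$-cells, and $n(\sigma)$ is the number of times
that the attaching path of $\sigma$ traverses a free edge.
\end{definition}

Cells added to $E$ contribute nothing. So neither a Dehn filling nor a Dehn
extension along a torus in $E$ changes the length.

\subsection{$L^2$-Betti numbers}\label{Subsec-L2}
For a finite complex $Y$ with a homomorphism to $\Gamma$ on the group of each
component, let $b_i^{(2)}(Y)$ be the von Neumann dimension of
$H_i(Y;\mathcal N\Gamma)$. We use these standard facts (\cite{Lu}).
\begin{itemize}
\item The alternating sum of the $b^{(2)}_i(Y)$ is $\chi(Y)$, and dimension is
additive in exact sequences.
\item For connected $Y$, $b_0^{(2)}(Y)=0$ if the image in $\Gamma$ is infinite.
\item For connected $Y$, $b_1^{(2)}(Y)$ depends only on the homomorphism
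$\phi:G=\pi_1(Y)\to\Gamma$, and we denote it by $b_1^{(2)}(G;\phi)$. It does not
increase when $G$ is replaced by a quotient through which $\phi$ factors.
\item A circle or a torus with infinite image has vanishing $L^2$-Betti numbers.
So does an admissible manifold, with respect to its own group.
\end{itemize}

\begin{lemma}\label{acyclic}
Under the assumptions of Theorem \ref{main-general}, the induced homomorphism
$\phi:\pi_1(N)\to\Gamma=\pi_1(M)$ satisfies $b_1^{(2)}(\pi_1(N);\phi)=0$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is locally indicable (\cite{Ho}), so it is a Lewin group by
\cite{SP}. Together with \cite{JL}, this says that the division ring which
computes von Neumann ranks is the universal division ring of fractions of
$\QQ\Gamma$. In particular, the von Neumann rank of a matrix over $\QQ\Gamma$ is
at least the rank of its image under the augmentation. Regard the map $N\to M$
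as an inclusion. The finite free complex $C_*(M,N;\QQ\Gamma)$ is acyclic after
augmentation, so its $L^2$-Betti numbers vanish. Those of $M$ vanish too, hence
so do those of $N$.
\end{proof}

\section{The relatively presented case}\label{Sec-relative}

The target is controlled by the following estimate:

\begin{prop}\label{relBound}
Let $M$ be admissible, and let $(P,E)$ be a relative presentation for
$\phi:G\to\Gamma=\pi_1(M)$. Suppose that:
\begin{enumerate}[(a)]
\item either $\phi$ is surjective, or $M$ is hyperbolic and $\phi(G)$ is
nonabelian;
\item either $b_1(G)\leq1$, or $b_1^{(2)}(G;\phi)=0$.
\end{enumerate}
Then $\Vol(M)\leq\pi\,\ell(P,E)$.
\end{prop}

The proof occupies this section. We map $P$ into $M$ with small area in the
hyperbolic pieces, and show that the complement of the image carries only
abelian subgroups. We may assume that $M$ has a hyperbolic piece and that $P$ is
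$2$-dimensional. Fix $\epsilon>0$, and take the metric and the submanifold $O$
of Subsection \ref{Subsec-metric}.

\subsection{Straightening}
The \emph{$O$-area} of a surface in $\tilde M$ is the area of the part lying
over $O$. A geodesic triangle in $\tilde M$ with angles $\alpha,\beta,\gamma$
bounds a ruled disk, obtained by coning from a vertex. The curvature of this
disk is at most the ambient sectional curvature. By the Gauss-Bonnet formula,
its $O$-area is at most $\pi-\alpha-\beta-\gamma$.

\begin{lemma}\label{polygon}
Consider a closed geodesic polygon in $\tilde M$ with sides of positive length,
and let $\kappa$ be the sum of its exterior angles. It bounds a singular disk,
made of ruled triangles and geodesic segments, of $O$-area at most
$\kappa-2\pi$.
\end{lemma}

\begin{proof}
We induct on the number of sides. A bigon is a doubled segment and has
$\kappa=2\pi$. Otherwise let $x_0,x_1,x_2$ be consecutive vertices.

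If $x_0\neq x_2$, cut off the triangle that they span, and call its angles
$\alpha_0,\alpha_1,\alpha_2$. The exterior angle $\pi-\alpha_1$ disappears, and
those at $x_0$ and $x_2$ grow by at most $\alpha_0$ and $\alpha_2$. So $\kappa$
drops by at least $\pi-\alpha_0-\alpha_1-\alpha_2$, which bounds the $O$-area of
the triangle.

If $x_0=x_2$, delete the two sides at $x_1$. This removes an exterior angle equal
to $\pi$, and replaces two further corners by one. So $\kappa$ does not increase.
\end{proof}

\begin{lemma}\label{straight}
There is a map $f:P\to M$ inducing $\phi$ such that $Z=f(P)\cap O$ is a compact
$2$-rectifiable set of area at most $\pi\,\ell(P,E)$.
\end{lemma}

\begin{proof}
Let $\tilde P\to P$ be the principal $\Gamma$-covering given by $\phi$. We
construct an equivariant map $\tilde P\to\tilde M$.

Choose a component $\tilde E_i$ over each component of $E$. Its stabilizer $A_i$
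is elementary. If $A_i$ is trivial, let $Y_i$ be a point of $\tilde M$. Otherwise
let $Y_i=\Min(z)$, where $z$ generates an infinite cyclic normal subgroup of
$A_i$. The set $Y_i$ is convex and $A_i$-invariant, so there is an equivariant
map $\tilde E_i\to Y_i$. Extend these maps by translation. By Subsection
\ref{Subsec-metric}, the images of all the sets $gY_i$ meet $O$ within finitely
many points and closed geodesics.

The distance between any two of these convex sets is attained. This is clear if
one is a point. For $\Min(z)$ and $\Min(z')$, take a minimizing sequence of
pairs, and translate the pairs into a fixed compact set by elements
$g_n\in\Gamma$. The elements $g_nzg_n^{-1}$ and $g_nz'g_n^{-1}$ move a base point
a bounded distance. So they are constant along a subsequence, and we may pass to
a limit.

Consider one free edge from each orbit, and let $Y,Y'$ be the convex sets
associated with its ends. Map it to a path in $Y$, followed by a shortest segment
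from $Y$ to $Y'$, followed by a path in $Y'$. We call the middle segment a
\emph{bridge}. A bridge may be a point. If it is not, it makes an angle of at
least $\pi/2$ with every segment in $Y$ or $Y'$ that starts at the corresponding
endpoint.

Now take one $2$-cell $\sigma$ from each orbit outside the preimage of $E$, and
put $n=n(\sigma)$. If $n=0$, fill $\sigma$ inside the convex set containing the
image of its boundary. Otherwise the boundary maps to $n$ bridges, alternating
with $n$ paths in the convex sets. Homotope each of these paths, within its
convex set, to a geodesic segment, which we call a \emph{rim}. Discard the
bridges and rims of length zero. If anything is left, it is a closed polygon, and
we claim that $\kappa\leq n\pi$.

Let each bridge of positive length pay $\pi/2$ at each of its ends, and let each
bridge of length zero pay $\pi$ where it sits. A corner at which some bridge was
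discarded receives at least $\pi$. A corner at which only a rim was discarded
joins two bridges, and receives $\pi$. Any other corner joins a bridge to a rim.
It receives $\pi/2$, and its exterior angle is at most $\pi/2$. This proves the
claim.

By Lemma \ref{polygon}, we can fill $\sigma$ with $O$-area at most
$\pi\max\{n-2,0\}$. The resulting map descends to $f$. The set $Z$ lies in a
finite union of ruled triangles, geodesic arcs and points, and its area is as
stated.
\end{proof}

\subsection{Drilling a graph}
We need two facts about Euler characteristics of groups. Both follow from
Scott's compact core theorem (\cite{Sc}).

First, let $X$ be a compact, orientable, irreducible $3$-manifold with nonempty
boundary. A nontrivial finitely generated subgroup $H$ of $\pi_1(X)$ is the group
of a compact aspherical $3$-manifold with nonempty boundary and no boundary
spheres. So $H$ has a finite $2$-dimensional classifying space, and
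$\chi(H)\leq0$.

Second, a finitely generated torsion-free Kleinian group of infinite covolume
with $\chi=0$ is abelian. Indeed, its compact core is bounded by tori. If the
group were nonabelian, each of these tori would cut off a cusp, and the covolume
would be finite.

\begin{lemma}\label{drill}
Let $J$ be a component of $O$, and let $\Lambda\subset\Int J$ be a finite
connected graph whose group has nonabelian image in $\Gamma$. Let $X$ be the
exterior of $\Lambda$ in $M$. Suppose $H\leq\pi_1(X)$ is finitely generated with
$\chi(H)\geq0$. Then the image of $H$ in $\Gamma$ is abelian, or is conjugate into
the group of a component of $M\setminus J$.
\end{lemma}

\begin{proof}
Let $J'=J\cap X$. The graph $\Lambda$ lies in no ball, no solid torus, and no
collar of a torus of $\partial J$. In particular $X$ and $J'$ are irreducible.
Choose a maximal family of disjoint incompressible tori in $J'$, no two parallel
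and none boundary-parallel. Let $Q$ be the complementary piece which is adjacent
to $\Lambda$.

Let $T$ be a torus of the family. It is not boundary-parallel in $J$, since the
collar would have to contain $\Lambda$. As $J$ is hyperbolic, $T$ is compressible
in $J$. It bounds no solid torus in $J$, since that would also have to contain
$\Lambda$. So $T$ lies in a ball of $J$, and bounds a submanifold of that ball.
This submanifold has trivial image in $\Gamma$, so it misses $\Lambda$. It follows
that each component of $X\setminus Q$ either has trivial image in $\Gamma$, or is
a component of $M\setminus J$.

The manifold $Q$ is irreducible, and by maximality its incompressible tori are
boundary-parallel. It has a boundary component of genus at least $2$. By
Thurston's hyperbolization theorem (\cite{Th2}), $\pi_1(Q)$ is a Kleinian group of
infinite covolume, whose rank-$2$ cusps are the tori of $\partial Q$.

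Split $X$ along these tori, and let $H$ act on the Bass-Serre tree. Every edge
has exactly one vertex of type $Q$. If $H$ fixes a vertex of type $Q$, it is
abelian. If it fixes another vertex, the conclusion follows from the second
paragraph. So we may suppose that $H$ is nonabelian and fixes no vertex, and we
seek a contradiction.

The minimal invariant subtree expresses $H$ as a finite graph of groups. The edge
groups $H_e$ are finitely generated abelian, so the vertex groups $H_v$ are
finitely generated. A free product of two nontrivial subgroups of $\pi_1(X)$ has
$\chi\leq-1$. Hence no $H_e$ is trivial, and
$$0\leq\chi(H)=\sum_v\chi(H_v)-\sum_e\chi(H_e)=\sum_v\chi(H_v).$$
No term on the right is positive, so they all vanish.

Take a vertex $v$ of type $Q$ in the minimal subtree. Then $H_v$ is abelian. At
least two edges of the subtree meet at $v$, and their stabilizers in $H_v$ are
nontrivial. They are parabolic subgroups of $\pi_1(Q)$ with distinct fixed points,
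so they do not commute. This is the desired contradiction.
\end{proof}

\begin{lemma}\label{holes}
Let $f$ and $Z$ be as in Lemma \ref{straight}. The group of every component of
$O\setminus Z$ has abelian image in $\Gamma$.
\end{lemma}

\begin{proof}
Otherwise some component $J$ of $O$ contains a graph $\Lambda$ as in Lemma
\ref{drill} which misses $f(P)$. Then $f$ maps into the exterior $X$ of
$\Lambda$. Let $H=f_*(G)\leq\pi_1(X)$. It is a quotient of $G$, and it maps onto
the infinite group $\phi(G)$.

If $b_1(G)\leq1$, then $\chi(H)=1-b_1(H)+b_2(H)\geq0$. If $b_1^{(2)}(G;\phi)=0$,
then a $2$-dimensional classifying space of $H$ has $b^{(2)}_0=b^{(2)}_1=0$, and
again $\chi(H)\geq0$. By Lemma \ref{drill}, $\phi(G)$ is abelian or conjugate into
the group of a component $R$ of $M\setminus J$.

If $M$ is hyperbolic, $R$ is a boundary collar, so $\phi(G)$ is abelian either
way. This contradicts (a). If $\phi$ is surjective, we get $\pi_1(R)=\Gamma$. Then
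$\pi_1(J)$ fixes two distinct vertices of the tree dual to $\partial J$. So it
fixes an edge and is abelian, which is absurd.
\end{proof}

\subsection{The volume estimate}

\begin{proof}[Proof of Proposition \ref{relBound}]
By Lemma \ref{holes}, each component of $O\setminus Z$ lifts isometrically to
$\HH^3/A$ for some abelian Kleinian group $A$. The group $A$ fixes a point at
infinity. The unit vector field on $\HH^3$ pointing away from this point is
$A$-invariant, has bounded derivative, and has divergence $2$. We obtain such a
vector field $\xi$ on all of $O\setminus Z$.

For $r>0$, put $u_r(x)=\min\{1,\,d(x,Z)/r\}$. The field $u_r\xi$ extends by zero
to a Lipschitz field on $O$. Writing $Z_r$ for the $r$-neighborhood of $Z$, the
divergence theorem gives
$$2\int_O u_r\leq\frac{\vol(Z_r)}{r}+\area(\partial O).$$
Since $Z$ is compact and $2$-rectifiable, $\vol(Z_r)/r$ tends to $2\area(Z)$ as
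$r\to0$, (\cite[3.2.39]{Fe}). By Lemma \ref{straight} and \eqref{eqCore},
$$\Vol(M)-\epsilon\leq\vol(O)\leq\pi\,\ell(P,E)+\epsilon/2.$$
As $\epsilon$ was arbitrary, the proposition follows.
\end{proof}

\section{The $3$-manifold case}\label{Sec-manifold}

We now construct short relative presentations of the source. Throughout, $N$ and
$M$ are admissible, and $\phi:\pi_1(N)\to\Gamma=\pi_1(M)$ is a homomorphism. When
the source or the target is the trivial knot, our theorems are immediate.

\subsection{A relative presentation of linear length}

\begin{lemma}\label{linearLength}
Suppose every Seifert fibered piece of $N$ has elementary image. Then $\phi$ has
a relative presentation of length at most $2C_0\Vol(N)$.
\end{lemma}

\begin{proof}
Drill and triangulate each hyperbolic piece by Theorem \ref{JT}. This decomposes
$N$ along tori into triangulated blocks, solid tori, and Seifert fibered pieces.
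The blocks have at most $C_0\Vol(N)$ tetrahedra in total. Give the other parts
arbitrary triangulations. Reassemble the parts, using for each torus the mapping
cylinder of a simplicial approximation to the gluing map, taken after subdividing
the edges as needed. The result $P$ is homotopy equivalent to $N$.

Let $E$ be the disjoint union of the solid tori, the Seifert fibered pieces, and
the boundary tori and interior vertices of the blocks. Each component has
elementary image. A $2$-cell interior to a mapping cylinder runs over two free
edges, so it contributes nothing. Subdividing edges that lie in $E$ does not
change the length. The remaining $2$-cells outside $E$ are the interior triangles
of the blocks. There are at most $2C_0\Vol(N)$ of them, and each contributes at
most $1$.
\end{proof}

The number and the complexity of the Seifert fibered pieces are not bounded by the
volume, so the assumption of Lemma \ref{linearLength} is essential. If the
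regular fiber of a piece has nontrivial image, this image generates an infinite
cyclic normal subgroup of the image of the piece. So only the pieces whose fiber
is killed need attention.

\subsection{Knot exteriors}

\begin{lemma}\label{seifertKnot}
If $N$ is a knot exterior, every Seifert fibered piece $S$ of $N$ has elementary
image.
\end{lemma}

\begin{proof}
Suppose the fiber is killed. The piece $S$ is a torus knot exterior, a cable
space, or a composing space (\cite[Lemma VI.3.4]{JS}). In the first two cases, its
group modulo the fiber is $\ZZ/p*\ZZ/q$ or $\ZZ/p*\ZZ$. As $\Gamma$ is
torsion-free, the image is cyclic.

In the third case, the boundary torus of $S$ which faces the knot bounds the
exterior of a composite knot. This exterior contains $S$, and its meridian is the
fiber. A knot group is normally generated by its meridian, so the image of $S$ is
trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
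Knot groups have $b_1=1$. So the theorem follows from Lemmas \ref{linearLength}
and \ref{seifertKnot} and Proposition \ref{relBound}.
\end{proof}

\subsection{Rational homology equivalences}

\begin{lemma}\label{seifertL2}
If $b_1^{(2)}(\pi_1(N);\phi)=0$, every Seifert fibered piece $S$ of $N$ has
elementary image.
\end{lemma}

\begin{proof}
Suppose the fiber is killed and the image of $S$ is nontrivial. Let $F_0$ be the
surface underlying the base orbifold. As $\Gamma$ is torsion-free, the restriction
of $\phi$ to $\pi_1(S)$ factors through $\pi_1(F_0)$.

Replace $S$ by $F_0$, joining it to the rest of $N$ by the mapping cylinders of
the projections of the adjacent tori. Then attach a disk along each circle of
$\partial F_0$ with trivial image. Call the resulting complex $Y$, and let $F$ be
the union of $F_0$ and the disks. The group $\pi_1(Y)$ is a quotient of $\pi_1(N)$
through which $\phi$ factors. Hence $b_1^{(2)}(Y)=0$.

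Write $Y=F\cup Y'$, where $Y'$ consists of the rest of $N$, the cylinders and the
disks. Each component of $F\cap Y'$ is a disk or a circle with infinite image, so
$b_1^{(2)}(F\cap Y')=0$. The Mayer-Vietoris sequence gives $b_1^{(2)}(F)=0$. Also
$b_0^{(2)}(F)=0$, so $\chi(F)\geq0$. Thus $\pi_1(F)$ is cyclic, or the group of a
torus or a Klein bottle. Every torsion-free quotient of such a group is
elementary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-general}]
Combine Lemmas \ref{acyclic}, \ref{seifertL2} and \ref{linearLength} with
Proposition \ref{relBound}.
\end{proof}

\subsection{Proof of the refinements}
Let $N$ and $M$ be the exteriors of $K$ and $K'$, and let $\phi$ be the given
epimorphism.

\begin{proof}[Proof of Theorem \ref{main-refined}(1)]
Encircle each twist region by a crossing circle, and let $N^\circ$ be the exterior
of the augmented link. Agol and D.~Thurston decompose its interior into two ideal
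polyhedra, (the appendix of \cite{La}, cf.~\cite{Pu}). We use only the
combinatorics of this decomposition. After the gluing, there are $2t$ shaded
triangles, and $t+2$ white faces with $6t$ sides in total. A white face with a
single side would come from a kink in the diagram, so there is none.

Truncate the polyhedra, and glue back the solid tori to get a cell structure $P$
on $N$. Let $E$ be the union of $\partial N$ and the solid tori. The free edges are
the truncated ideal edges, so
$$\ell(P,E)=2t+6t-2(t+2)=6t-4.$$
Proposition \ref{relBound} gives the first inequality.

If $K$ is hyperbolic and alternating, take a prime, twist-reduced alternating
diagram. Then $\Vol(K)\geq\frac{v_8}{2}(t-2)$ by \cite{AST}, where $v_8=3.6638\ldots$
is the volume of the regular ideal octahedron. Hence
$$\Vol(K')\leq\frac{12\pi}{v_8}\Vol(K)+8\pi,$$
which gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-refined}(2)]
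We first find a piece of $N$ with nonabelian image. The JSJ graph of $N$ is a
tree. Each JSJ torus bounds a knot exterior on the side away from $K$, and if the
torus has trivial image then so does this exterior. Discard all such exteriors.
The remaining pieces form a subtree whose tori have nontrivial image. Commutation
is transitive on the nontrivial elements of $\Gamma$. So if all these pieces had
abelian image, $\Gamma$ would be abelian.

Let $N_0$ be a piece with nonabelian image. Elementary subgroups of $\Gamma$ are
abelian, so $N_0$ is hyperbolic by Lemma \ref{seifertKnot}.

An epimorphism between knot groups is induced by a homology equivalence of the
exteriors. Thus $b_1^{(2)}(N)=0$ by Lemma \ref{acyclic}. Attach a cone to each JSJ
torus in $\partial N_0$ with trivial image. This turns $N_0\subset N$ into
$N_0^+\subset N^+$, with $b_1^{(2)}(N^+)=0$. Decompose $N^+$ into $N_0^+$ and the
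union of the other pieces with the cones. The two parts meet in cones and in tori
with infinite image. By the Mayer-Vietoris sequence, $b_1^{(2)}(N_0^+)=0$.

Apply Lemma \ref{linearLength} to $N_0$, and add the cones to $E$. This gives a
relative presentation for $\pi_1(N_0^+)\to\Gamma$ of length at most
$2C_0\Vol(N_0)$. Since the image is nonabelian and $M$ is hyperbolic, Proposition
\ref{relBound} applies.
\end{proof}

\section{Conclusions}

Long Dehn fillings and complicated Seifert fibered pieces increase the
presentation length of a knot group without bound. They do not, however, allow it
to map onto knot groups of unbounded volume. What remains of Simon's question is
the value of the constant. Our method does not reach $C=1$, because it passes
through the area of a $2$-complex, and this loses a factor even for the identity
map. For the related order given by ribbon concordance, the sharp inequality was
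proved for fibered knots by Agol and Ren (\cite{AR}). It would be interesting to
decide whether it holds for epimorphisms between fibered knot groups.

\end{document}
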